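\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage{chngcntr}
\usepackage[colorlinks=true]{hyperref}
\counterwithout{subsection}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bb}{\overline{\beta}}
\newcommand{\mm}{\overline{m}}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\title[Yano's conjecture corrected]{Yano's conjecture: a counterexample and the corrected formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

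\begin{document}

\begin{abstract}
Yano's conjecture on the generic \(b\)-exponents of irreducible plane curves is false as stated. We give a short proof of a corrected formula, valid for every plane branch, and determine exactly when it agrees with Yano's.
\end{abstract}

\maketitle

\section{Introduction}

Let \(f\) be a holomorphic germ with an isolated critical point and Milnor number \(\mu\). Its \emph{Bernstein--Sato polynomial} \(b_f(s)\) is the monic generator of the ideal of polynomials \(b(s)\) such that
\[ b(s) f^s \in D[s] \cdot f^{s+1}, \]
where \(D\) is the ring of germs of differential operators. Malgrange \cite{Mal75} identified \(b_f(s)/(s+1)\) with the minimal polynomial of an operator \(-\partial_t t\) on a vector space of dimension \(\mu\). The \(\mu\) eigenvalues of \(\partial_t t\), counted with multiplicity, are the \emph{\(b\)-exponents} of \(f\).

The monodromy determines the \(b\)-exponents modulo \(\ZZ\), but they can jump in a \(\mu\)-constant family. For a plane branch, Yano \cite{Yan82} wrote down a list of \(\mu\) numbers depending only on the characteristic sequence, and conjectured that they are the generic \(b\)-exponents. For one Puiseux pair this was proved by Cassou-Nogu\`es \cite{CN88} and again by Saito \cite{Sai89}. When the monodromy has simple eigenvalues, it was proved for two pairs by Artal Bartolo, Cassou-Nogu\`es, Luengo and Melle-Hern\'andez \cite{ACLM17}, and for any number of pairs by Blanco \cite{Bla19}. The unrestricted statement is the main theorem of Blanco's paper \cite{Bla21}.

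\textbf{We do not reprove that theorem as stated, because it is false.} For the characteristic sequence \((20,24,39)\), that of the curve
\[ (y^5-x^6)^4-x^{27}=0, \]
Yano's list contains \(7/60\) twice, once for each Puiseux pair, and does not contain \(67/60\). However, the periods of a \(2\)-form vanishing at the origin only involve exponents \(\geq 8/60\). So \(\dd x\wedge \dd y\) is the only form that can produce \(7/60\), and it produces it at most once. As a result, \(67/60\) is a \(b\)-exponent of \emph{every} branch in this class (Theorem~\ref{thm:counter}). The conjecture thus fails even if multiplicities are ignored.

What we prove instead is a formula for the generic \(b\)-exponents of an arbitrary plane branch, again in terms of the characteristic sequence alone (Theorem~\ref{thm:main}). Equal candidates coming from different Puiseux pairs must be matched with different monomials, and each unmatched candidate moves up by one. This proves Yano's conjecture in every topological class in which it is true (Corollary~\ref{cor:yano}). The proof rests on one explicit loop for each Puiseux pair, the Beta integral, and linear algebra. It needs no resolution of singularities, semi-stable reduction, twisted cohomology, computation of the monodromy or semicontinuity theorem.

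Several ingredients come from earlier work. Reading the \(b\)-exponents from the coefficients of periods is due to Varchenko \cite{Var80}, and Lemma~\ref{lem:periods} is a variant of his result. The equations of a branch and their deformations are Teissier's \cite{Tei}, and our rescaling of them is in the spirit of \cite{GT00}. Leading terms attached to the Puiseux pairs were studied by Loeser \cite{Loe88} and Lichtin \cite{Lic89}, and Beta integrals appear in \cite{CN88, ACLM17}. Perturbing one of Teissier's equations by one monomial, so as to make one coefficient non-zero, is an idea of \cite{Bla19, Bla21}; see \cite{BG26} for explicit formulas for the related residues of the complex zeta function. For the reducible curve \(y^4=x^6\), an extension of Yano's formula was found to fail in a similar way in \cite{ACLM18}. The main new step here is the rank computation in Proposition~\ref{prop:rank}.

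The paper has two parts. The first holds in any dimension: Section~\ref{sec:brieskorn} recalls the Brieskorn lattice and Section~\ref{sec:periods} expresses the \(b\)-exponents through periods. The second concerns plane branches. Section~\ref{sec:yano} states the conjecture, Section~\ref{sec:monomials} contains the arithmetic that we need, and Section~\ref{sec:deformation} defines the deformation. A matrix of period coefficients is constructed in Section~\ref{sec:branch-periods}, and its rank is found in Section~\ref{sec:rank}. The corrected formula and the counterexample are in Section~\ref{sec:generic}.

\section{General results}

\subsection{Brieskorn lattice} \label{sec:brieskorn}

Let \(f:(\CC^{m+1},\boldsymbol{0})\to(\CC,0)\), \(m\geq 1\), have an isolated critical point. Its Brieskorn lattice is
\[ H'' := \Omega^{m+1}_{\boldsymbol 0}\big/\,\dd f\wedge \dd\Omega^{m-1}_{\boldsymbol 0}, \]
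on which \(t\) acts as multiplication by \(f\). We use the following classical facts \cite{Bri70, Seb70, Mal74}.
\begin{enumerate}
\item \(H''\) is a free \(\CC\{t\}\)-module of rank \(\mu\).
\item The Gauss--Manin connection \(\partial_t\) on \(H''[t^{-1}]\) is regular. Hence the saturation \(\widetilde H'' := \sum_{k\geq 0}(\partial_t t)^kH''\) is also free of rank \(\mu\).
\item Let \(\gamma(t)\) be a continuous, possibly multivalued, family of \(m\)-cycles in the Milnor fibers. The period \(\omega\mapsto\int_{\gamma(t)}\omega/\dd f\) defines a \(\CC\{t\}[t^{-1}]\)-linear map on \(H''[t^{-1}]\) that transforms \(\partial_t\) into \(\dd/\dd t\).
\end{enumerate}
By definition, the \(b\)-exponents are the roots of the characteristic polynomial of \(\partial_t t\) on \(\widetilde H''/t\widetilde H''\).

\subsection{Periods of integrals} \label{sec:periods}

Let \(\gamma_1(t),\dots,\gamma_g(t)\) be families of cycles as above, whose periods are convergent Puiseux series
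\[ \int_{\gamma_j(t)}\frac{\omega}{\dd f}=\sum_{\alpha>0}\ell_{j,\alpha}(\omega)\,t^{\alpha-1}. \]
Suppose given subsets \(I(\alpha)\subseteq\{1,\dots,g\}\), for \(\alpha\in\QQ\), that depend only on \(\alpha\) modulo \(\ZZ\). For \(\alpha>0\) put
\[ \ell_\alpha(\omega):=\big(\ell_{j,\alpha}(\omega)\big)_{j\in I(\alpha)},\qquad S_\alpha:=\ell_\alpha\big(\Omega^{m+1}_{\boldsymbol 0}\big)\subseteq\CC^{I(\alpha)}, \]
and put \(S_\alpha:=0\) for \(\alpha\leq 0\). Multiplication by \(f\) shows that \(S_{\alpha-1}\subseteq S_\alpha\).

\begin{lemma} \label{lem:periods}
Assume that \(\sum_{0<\alpha\leq 1}\#I(\alpha)=\mu\) and that \(S_\alpha=\CC^{I(\alpha)}\) for all large \(\alpha\). Then the \(b\)-exponents of \(f\) are the rational numbers \(\alpha>0\), each taken \(\dim S_\alpha-\dim S_{\alpha-1}\) times.
\end{lemma}

\begin{proof}
The convergent series \(\sum_{\alpha>0}v_\alpha t^{\alpha-1}\) with \(v_\alpha\in\CC^{I(\alpha)}\) form a free \(\CC\{t\}\)-module \(P\) of rank \(\mu\). Those with all \(v_\alpha\in S_\alpha\) form a submodule \(L\), also of rank \(\mu\). The operator \(\partial_t t\) multiplies the term of index \(\alpha\) by \(\alpha\).

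The map \(\Pi(\omega):=\sum_\alpha \ell_\alpha(\omega)t^{\alpha-1}\) extends to a linear map \(H''[t^{-1}]\to P[t^{-1}]\) commuting with \(\partial_t\). So \(L':=\Pi(\widetilde H'')\) is a \(\partial_t t\)-stable submodule of \(L\). Fix \(\alpha\) and an integer \(k\geq\alpha\). Choose a polynomial equal to \(1\) at \(\alpha\) and to \(0\) at the finitely many other \(\alpha'\in(0,k]\) with \(I(\alpha')\neq\emptyset\). Evaluating it at \(\partial_t t\) and applying the result to \(\Pi(\omega)\) gives \(\ell_\alpha(\omega)t^{\alpha-1}\in L'+t^kP\). Thus \(L\subseteq L'+t^kP\) for all \(k\), and \(L=L'\) by Krull's intersection theorem.

Now \(\Pi:\widetilde H''\to L\) is a surjection of free modules of the same rank, hence an isomorphism. Therefore \(\widetilde H''/t\widetilde H''\cong L/tL=\bigoplus_\alpha (S_\alpha/S_{\alpha-1})\,t^{\alpha-1}\), compatibly with \(\partial_t t\).
\end{proof}

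\section{The case of plane branches}

\subsection{Yano's conjecture} \label{sec:yano}

From now on, \(f\in\CC\{x,y\}\) is irreducible with characteristic sequence \((n,\beta_1,\dots,\beta_g)\), \(g\geq1\). Put \(e_0:=n\), \(e_i:=\gcd(e_{i-1},\beta_i)\) and \(n_i:=e_{i-1}/e_i\geq 2\), so that \(e_g=1\). The semigroup \(\Gamma\) of the branch is generated by
\[ \bb_0=n,\qquad \bb_1=\beta_1,\qquad \bb_{i+1}=n_i\bb_i+\beta_{i+1}-\beta_i\quad(1\leq i<g), \]
and it determines the characteristic sequence \cite[Ch.~II]{Zar}. The integer \(\mm_i:=\bb_i/e_i\) is prime to \(n_i\). By induction,
\begin{equation} \label{eq:sum}
\sum_{i=1}^j(n_i-1)\bb_i=n_j\bb_j-\beta_j .
\end{equation}
The Milnor number equals the conductor of \(\Gamma\), see \cite[\S 10]{Mil68} and \cite[Ch.~II]{Zar}. That is,
\[ \mu=n_g\bb_g-\beta_g-n+1=\sum_{j=1}^g e_j(n_j-1)(\mm_j-1). \]

For \(1\leq j\leq g\) and \(\alpha\in\QQ\) define
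\[ \sigma_j:=\frac{n+\beta_j}{e_{j-1}\bb_j},\qquad I(\alpha):=\big\{\,j \ \big|\ n_j\bb_j\alpha\in\ZZ,\ \ \bb_j\alpha\notin\ZZ,\ \ e_{j-1}\alpha\notin\ZZ\,\big\}. \]
Since \(n<\beta_j\leq\bb_j\) and \(e_{j-1}\geq2\), we have \(0<\sigma_j<1\). For \(k\in\ZZ\), the index \(j\) lies in \(I\big(k/(n_j\bb_j)\big)\) exactly when neither \(n_j\) nor \(\mm_j\) divides \(k\). Counting such \(k\) gives
\begin{equation} \label{eq:count}
I(1)=\emptyset,\qquad \sum_{0<\alpha<1}\#I(\alpha)=\mu .
\end{equation}
Yano gave his list by a generating function. We use the equivalent form in which it appears in the main theorem of \cite{Bla21}.

\begin{conjecture}[Yano \cite{Yan82}]
There is a \(\mu\)-constant deformation of \(f\) whose generic member has as \(b\)-exponents the multiset
\begin{equation} \label{eq:yano}
\bigsqcup_{j=1}^g\big\{\,\alpha\ \big|\ j\in I(\alpha),\ \ \sigma_j\leq\alpha<\sigma_j+1\,\big\}.
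\end{equation}
\end{conjecture}

For \(0<\alpha<1\) let \(Y(\alpha):=\{j\in I(\alpha)\mid\sigma_j\leq\alpha\}\). In the list \eqref{eq:yano}, \(\alpha\) has multiplicity \(\#Y(\alpha)\) and \(\alpha+1\) has multiplicity \(\#I(\alpha)-\#Y(\alpha)\).

\subsection{Standard monomials} \label{sec:monomials}

We identify a monomial \(u^a=u_0^{a_0}\cdots u_{g+1}^{a_{g+1}}\) with its exponent \(a\in\ZZ_{\geq0}^{g+2}\). It is \emph{standard} if \(a_i<n_i\) for \(1\leq i\leq g\). For \(1\leq j\leq g\) set
\[ s_j(a):=a_{j+1}+n_{j+1}a_{j+2}+\dots+n_{j+1}\cdots n_g\,a_{g+1},\qquad w_j(a):=\sum_{i=0}^j a_i\bb_i+n_j\bb_j\,s_j(a). \]
In particular \(w_j(u_{g+1})=e_{j-1}\bb_j\). If \(a\) is standard, then \(s_j(a)\) determines \(a_{j+1},\dots,a_{g+1}\). For \(j<g\), the definitions give
\begin{equation} \label{eq:step}
s_j(a)=a_{j+1}+n_{j+1}s_{j+1}(a),\qquad w_{j+1}(a)-w_j(a)=(\beta_{j+1}-\beta_j)\,s_j(a).
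\end{equation}

\begin{lemma} \label{lem:semigroup}
Every \(w\in e_j\ZZ\) can be written in exactly one way as \(\sum_{i=0}^j a_i\bb_i\), with integers \(a_i\) such that \(0\leq a_i<n_i\) for \(i\geq1\). If \(w>n_j\bb_j-\beta_j-n\), then \(a_0\geq0\).
\end{lemma}

\begin{proof}
The class of \(\bb_i\) generates the group \(e_i\ZZ/e_{i-1}\ZZ\), of order \(n_i\). This determines \(a_j,\dots,a_1,a_0\) in turn. If \(a_0<0\), then \(w\leq n_j\bb_j-\beta_j-n\) by \eqref{eq:sum}.
\end{proof}

Hence, for \(1\leq i\leq g\) and \(\rho\in e_i\ZZ_{\geq0}\), there is a unique standard monomial \(M_{i,\rho}\) in \(u_0,\dots,u_i\) with \(w_i(M_{i,\rho})=n_i\bb_i+\rho\). Since \(e_{i-1}\) divides \(n_i\bb_i\), the monomial \(M_{i,0}\) does not involve \(u_i\). The numbers \(d_j(i,\rho):=w_j(M_{i,\rho})-w_j(u_i^{n_i})\) satisfy
\begin{equation} \label{eq:d}
d_j(i,\rho)=\rho\quad\text{if } j\geq i,\qquad d_j(i,\rho)\geq\rho+\beta_i-\beta_j\quad\text{if } j<i.
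\end{equation}
The equality is clear. The inequality follows from \eqref{eq:step}, because \(s_k(M_{i,\rho})<n_{k+1}\cdots n_i=s_k(u_i^{n_i})\) for \(k<i\).

Now fix a rational number \(\alpha>0\) and define
\[ \nu_j(a):=e_{j-1}\bb_j\,\alpha-n-\beta_j-w_j(a),\qquad W_j(\alpha):=\{\,a\text{ standard}\mid\nu_j(a)\geq0\,\}. \]
The set \(W_j(\alpha)\) is finite, and it is non-empty if and only if \(\alpha\geq\sigma_j\). If \(j\in I(\alpha)\), then \(\nu_j(a)\in e_j\ZZ\). From \eqref{eq:step} we get
\begin{equation} \label{eq:nu}
\nu_{k+1}(a)-\nu_k(a)=(\beta_{k+1}-\beta_k)\big(e_k\alpha-1-s_k(a)\big).
\end{equation}

\begin{lemma} \label{lem:nu}
Let \(a\) be standard.
\begin{enumerate}
\item If \(\nu_i(a)\geq0\), then \(s_i(a)<e_i\alpha\), and \(\nu_i(a)<\nu_j(a)+\beta_j-\beta_i\) for all \(j>i\).
\item If \(j\in I(\alpha)\) and \(s_j(a)+1<e_j\alpha\), there is a standard \(a'\) with
\[ \nu_i(a')<0\ \ (i<j),\qquad\nu_j(a')=0,\qquad\nu_i(a')=\nu_i(a)-\nu_j(a)\ \ (i>j). \]
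\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have \(n_i\bb_i s_i(a)\leq w_i(a)<e_{i-1}\bb_i\alpha\), so \(s_i(a)<e_i\alpha\). By \eqref{eq:step}, \(s_k(a)<e_k\alpha\) for all \(k\geq i\). Now add up \eqref{eq:nu} for \(i\leq k<j\).

(2) The number \(n_j\bb_j(e_j\alpha-s_j(a))-\beta_j-n\) is a multiple of \(e_j\) larger than \(n_j\bb_j-\beta_j-n\). Write it as \(\sum_{i\leq j}a'_i\bb_i\) by Lemma~\ref{lem:semigroup}, and put \(a'_i:=a_i\) for \(i>j\). Then \(a'\) is standard and \(\nu_j(a')=0\). For \(k\geq j\) we have \(s_k(a')=s_k(a)\). For \(k<j\) we have
\[ s_k(a')+1\leq n_{k+1}\cdots n_j\,(s_j(a)+1)<e_k\alpha . \]
The two remaining claims follow from \eqref{eq:nu}.
\end{proof}

\subsection{A \texorpdfstring{\(\mu\)}{mu}-constant deformation} \label{sec:deformation}

Consider the functions of \(x,y\) defined recursively by
\begin{equation} \label{eq:tower}
u_0=x,\qquad u_1=y,\qquad u_{i+1}=u_i^{n_i}-\sum_{\rho\in e_i\ZZ_{\geq0}}\lambda_{i,\rho}M_{i,\rho}(u)\quad(1\leq i\leq g),
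\end{equation}
where \(\lambda_{i,0}\neq0\) and the \(i\)-th sum lies in \(\CC\{u_0\}[u_1,\dots,u_i]\). For \(i\geq 1\), the function \(u_i\) is a monic polynomial in \(y\) of degree \(n/e_{i-1}\). The standard monomials with \(a_0=0\) are therefore monic, with exactly one in each degree, and form a basis of \(\CC\{x\}[y]\) over \(\CC\{x\}\). The next lemma is essentially contained in \cite{Tei}.

\begin{lemma} \label{lem:tower}
In suitable coordinates, \(f=u_{g+1}\) for some system \eqref{eq:tower}. Conversely, for every such system, \(u_{g+1}\) is irreducible with semigroup \(\Gamma\).
\end{lemma}

\begin{proof}
Choose coordinates with \(f(0,y)=y^n\). The unfolding \(y^n+t_{n-2}y^{n-2}+\dots+t_0\) is versal for right equivalence \cite[\S 8]{AGV}, so we may assume that \(f\in\CC\{x\}[y]\) is monic of degree \(n\). Let \(v\) denote intersection multiplicity with \(f\). For \(1\leq i\leq g\), let \(u_i\) be the minimal polynomial of a Puiseux root of \(f\) truncated just before \(x^{\beta_i/n}\). It is monic of degree \(n/e_{i-1}\), and \(v(u_i)=\bb_i\) \cite[Ch.~II, \S3]{Zar}. Take \(u_1\) as the new coordinate \(y\), and set \(u_0:=x\), \(u_{g+1}:=f\).

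The polynomial \(u_i^{n_i}-u_{i+1}\) has degree less than \(n/e_i\), so it is a convergent sum of standard monomials in \(u_0,\dots,u_i\). Its value under \(v\) is \(n_i\bb_i\), and these monomials have distinct values by Lemma~\ref{lem:semigroup}. This gives \eqref{eq:tower}.

Conversely, substitute \(u_{g+1}=0\), \(u_0=\tau^n\) and \(u_i=\tau^{\bb_i}U_i\) in \eqref{eq:tower}, and divide the \(i\)-th equation by \(\tau^{n_i\bb_i}\). At \(\tau=0\) the system is triangular, and it has a solution \(\kappa\) with non-zero entries:
\begin{equation} \label{eq:kappa}
\kappa_0=1,\qquad\kappa_i^{n_i}=\lambda_{i,0}M_{i,0}(\kappa_0,\dots,\kappa_{i-1})\quad(1\leq i\leq g).
\end{equation}
The Jacobian at \(\kappa\) is non-zero. The implicit function theorem gives an arc with \(x=\tau^n\), on which \(u_{g+1}\) vanishes and \(u_i\) has order \(\bb_i\). Since \(\gcd(\bb_0,\dots,\bb_g)=1\), the arc is a primitive parametrization of a branch. The Weierstrass polynomial of this branch has degree \(n\) and divides \(u_{g+1}\), so the two are equal. The local ring of the branch is spanned over \(\CC\{x\}\) by the standard monomials in \(u_1,\dots,u_g\). Their orders are distinct modulo \(n\), so the semigroup is \(\Gamma\).
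\end{proof}

Fix a system \eqref{eq:tower} for \(f\) and a solution \(\kappa\) of \eqref{eq:kappa}. Introduce finitely many parameters
\[ c=(c_{i,\rho}),\qquad 1\leq i\leq g,\quad\rho\in e_i\ZZ,\quad0<\rho<e_{i-1}\bb_i, \]
and set \(c_{i,\rho}:=0\) for the other indices. Replace \(\lambda_{i,\rho}\) by \(\lambda_{i,\rho}+c_{i,\rho}\) in \eqref{eq:tower}. The functions \(u_i\) now depend on \(c\), and we put \(f_c:=u_{g+1}\). By Lemma~\ref{lem:tower}, \(f_c\) is a \(\mu\)-constant deformation of \(f=f_0\) over an affine space.

\subsection{Periods of plane branches} \label{sec:branch-periods}

View \(E_i:=u_i^{n_i}-\sum_\rho(\lambda_{i,\rho}+c_{i,\rho})M_{i,\rho}-u_{i+1}\) as a function of independent variables \(u_0,\dots,u_{g+1}\). The curve \(f_c=t\) is then given by \(E_1=\dots=E_g=0\), \(u_{g+1}=t\). Differentiate the identities \(E_i(u(x,y))=0\) with respect to \(y\), and apply Cramer's rule to the unknown \(\partial u_1/\partial y=1\). This gives
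\begin{equation} \label{eq:cramer}
\partial f_c/\partial y=\det\big(\partial E_i/\partial u_k\big)_{1\leq i,k\leq g}.
\end{equation}

Fix \(j\in\{1,\dots,g\}\) and rescale:
\[ u_i=\tau^{w_j(u_i)}U_i,\qquad U_{g+1}=1,\qquad t=\tau^{e_{j-1}\bb_j},\qquad z_{i,\rho}=c_{i,\rho}\,\tau^{d_j(i,\rho)}. \]
Dividing \(E_i\) by \(\tau^{n_iw_j(u_i)}\) yields
\[ F_i:=U_i^{n_i}-\sum_\rho\big(\lambda_{i,\rho}\tau^{d_j(i,\rho)}+z_{i,\rho}\big)M_{i,\rho}(U)-\tau^{\delta_i}U_{i+1}, \]
where \(\delta_i=\beta_{i+1}-\beta_i\) for \(i<j\) and \(\delta_i=0\) for \(i\geq j\). We treat \(\tau\) and \(z\) as independent variables. By \eqref{eq:d}, the \(F_i\) are holomorphic for bounded \(U\) and small \((\tau,z)\). At \((\tau,z)=(0,0)\) they reduce to
\[ U_i^{n_i}-\lambda_{i,0}M_{i,0}\ \ (i<j),\qquad U_j^{n_j}-\lambda_{j,0}M_{j,0}-U_{j+1},\qquad U_i^{n_i}-U_{i+1}\ \ (i>j). \]
Let \(\Delta:=\det(\partial F_i/\partial U_k)_{1\leq i,k\leq g}\). At \((0,0)\) this matrix is block triangular, with a lower triangular block for \(i,k<j\) and an upper triangular block for \(i,k\geq j\). So there \(\Delta=\prod_{i=1}^g n_iU_i^{n_i-1}\).

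Let \(\theta\) run along Pochhammer's contour, the commutator of loops around \(0\) and \(1\). Choose continuous roots
\[ \kappa_j^{n_j}\xi^{\mm_j}=-\theta,\qquad\eta^{n_j}=1-\theta. \]
The contour has winding number zero around both points, so \(\xi\) and \(\eta\) return to their initial values. By \eqref{eq:kappa},
\begin{equation} \label{eq:loop}
U_i=\kappa_i\,\xi^{\bb_i/e_{j-1}}\ \ (0\leq i<j),\qquad U_j=\eta,\qquad U_i=1\ \ (i>j)
\end{equation}
is a closed loop of solutions of \(F_1=\dots=F_g=0\) at \((\tau,z)=(0,0)\), and \(\Delta\neq0\) along it. Keep \(U_0\) unchanged and apply the implicit function theorem along this compact loop. We obtain a closed loop of solutions for all small \((\tau,z)\), depending holomorphically on \((\tau,z)\).

For any fixed \(c\), we have \(z\to0\) as \(\tau\to0\). So we get a continuous family of loops \(\gamma_j(t)\) in the curves \(f_c=t\). They shrink to the origin, and thus lie in the Milnor fibers. Up to a sign convention, \(\dd x\wedge\dd y/\dd f_c=\dd x/(\partial f_c/\partial y)\). By \eqref{eq:sum},
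\[ \sum_{i=1}^g(n_i-1)\,w_j(u_i)=e_{j-1}\bb_j-\beta_j, \]
so \eqref{eq:cramer} reads \(\partial f_c/\partial y=t\,\tau^{-\beta_j}\Delta\). Hence, for \(h\in\CC\{x,y\}\),
\begin{equation} \label{eq:period}
\int_{\gamma_j(t)}\frac{h\,\dd x\wedge\dd y}{\dd f_c}=t^{\sigma_j-1}\oint h\big(\tau^nU_0,\tau^{\beta_1}U_1\big)\frac{\dd U_0}{\Delta}.
\end{equation}
The last integral is holomorphic in \(\tau\), so we are in the setting of Section~\ref{sec:periods}.

For rational \(\alpha>0\), let \(A(\alpha)\) be the matrix with entries
\[ A_{j,a}:=\ell_{j,\alpha}(u^a\,\dd x\wedge\dd y),\qquad j\in I(\alpha),\quad a\text{ standard}. \]
They are functions of \(c\). By \eqref{eq:period}, \(\ell_\alpha(h\,\dd x\wedge \dd y)=0\) when \(h\) lies in a high enough power of the maximal ideal. Modulo that power, every \(h\) is a linear combination of standard monomials. Thus \emph{for every \(c\), the space \(S_\alpha\) of \(f_c\) is the column space of \(A(\alpha)\).}

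\begin{proposition} \label{prop:entries}
The entry \(A_{j,a}\) is a polynomial in \(c\). Writing \(\nu:=\nu_j(a)\), we have:
\begin{enumerate}
\item if \(\nu<0\), then \(A_{j,a}=0\);
\item if \(\nu<d_j(i,\rho)\), then \(\partial A_{j,a}/\partial c_{i,\rho}=0\);
\item if \(\nu=0\), then \(A_{j,a}\) is a non-zero constant;
\item if \(\nu>0\) and \(\alpha<1\), then \(c_{j,\nu}\) is one of the parameters, and \(\partial A_{j,a}/\partial c_{j,\nu}\) is a non-zero constant.
\end{enumerate}
\end{proposition}

\begin{proof}
The function \(\Phi(\tau,z):=\oint U^a\,\dd U_0/\Delta\) is holomorphic near \((0,0)\). Since \(u^a=\tau^{w_j(a)}U^a\), formula \eqref{eq:period} shows that \(A_{j,a}\) is the coefficient of \(\tau^\nu\) in
\[ \Phi\big(\tau,(c_{i,\rho}\tau^{d_j(i,\rho)})_{i,\rho}\big). \]
Every parameter has \(d_j(i,\rho)>0\). So \(A_{j,a}\) is a polynomial, and (1) and (2) hold. In case (3), \(A_{j,a}=\Phi(0,0)\). In case (4), \(\nu\) is a multiple of \(e_j\) smaller than \(e_{j-1}\bb_j\), and the derivative equals \((\partial\Phi/\partial z_{j,\nu})(0,0)\). It remains to see that these two numbers are non-zero. Below, \(\doteq\) denotes equality up to a non-zero constant factor.

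For integers \(k,l\), put \(p=k/\mm_j\) and \(q=l/n_j\). Pochhammer's formula for the Beta function \cite[\S12.43]{WW} gives
\[ K(k,l):=\oint\xi^k\eta^{l-n_j}\frac{\dd\xi}{\xi}\doteq\oint\theta^{p-1}(1-\theta)^{q-1}\dd\theta\doteq(1-e^{2\pi\imath p})(1-e^{2\pi\imath q})B(p,q). \]
This is non-zero when none of \(p\), \(q\), \(p+q\) is an integer. Suppose that
\begin{equation} \label{eq:congruence}
e_{j-1}k+\bb_j\,l\equiv e_{j-1}\bb_j\,\alpha\pmod{n_j\bb_j},
\end{equation}
that is, \(p+q\equiv e_j\alpha\) modulo \(\ZZ\). Then \(p\in\ZZ\) would force \(e_{j-1}\alpha\in\ZZ\), and \(q\in\ZZ\) would force \(\bb_j\alpha\in\ZZ\), while \(p+q\in\ZZ\) would force both. Since \(j\in I(\alpha)\), \emph{the congruence \eqref{eq:congruence} implies \(K(k,l)\neq0\) and \(l\neq0\).}

Along \eqref{eq:loop} we have \(U^a\,\dd U_0\big/\prod_{1\leq i\leq g,\,i\neq j}U_i^{n_i-1}\doteq\xi^kU_j^{a_j}\,\dd\xi/\xi\) for some \(k\in\ZZ\). By \eqref{eq:sum},
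\begin{equation} \label{eq:k}
e_{j-1}k+\bb_j(a_j+1)=n+\beta_j+\sum_{i=0}^j a_i\bb_i\equiv e_{j-1}\bb_j\,\alpha-\nu\pmod{n_j\bb_j}.
\end{equation}
As \(\Phi(0,0)\doteq K(k,a_j+1)\), this proves (3).

For (4), set \(\tau\) and all the \(z_{i,\rho}\) equal to zero, except for \(\zeta:=z_{j,\nu}\). Write \(M:=M_{j,\nu}\). In \eqref{eq:loop} only \(U_j\) moves with \(\zeta\), according to \(U_j^{n_j}-\zeta M=\eta^{n_j}\). The Jacobian matrix keeps its block triangular shape, so
\[ \Phi\doteq\oint\frac{\xi^k\,U_j^{a_j}}{n_jU_j^{n_j-1}-\zeta\,\partial M/\partial U_j}\,\frac{\dd\xi}{\xi}. \]
Here \(M\doteq\xi^{k'}U_j^{l'}\) with \(e_{j-1}k'+\bb_jl'=n_j\bb_j+\nu\). At \(\zeta=0\) we have \(\partial U_j/\partial\zeta=M/(n_j\eta^{n_j-1})\). The derivative of the first fraction at \(\zeta=0\) is therefore
\[ \frac{l}{n_j^2}\,\xi^k\eta^{a_j+1-2n_j}M,\qquad\text{where } l:=a_j+1+l'-n_j. \]
Hence \((\partial\Phi/\partial z_{j,\nu})(0,0)\doteq l\,K(k+k',l)\). By \eqref{eq:k}, the pair \((k+k',l)\) satisfies \eqref{eq:congruence}, and (4) follows.
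\end{proof}

\subsection{The rank of the period matrix} \label{sec:rank}

Exponents larger than one need no genericity.

\begin{lemma} \label{lem:large}
If \(\alpha>1\), then \(\rank A(\alpha)=\#I(\alpha)\) for every \(c\).
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:nu}(2) to \(a=0\) and each \(j\in I(\alpha)\). By Proposition~\ref{prop:entries}(1) and (3), the resulting columns form a triangular matrix with non-zero constants on the diagonal.
\end{proof}

For \(0<\alpha<1\) and \(J\subseteq I(\alpha)\), put \(W_J(\alpha):=\bigcup_{j\in J}W_j(\alpha)\). Define
\begin{equation} \label{eq:r}
r(\alpha):=\min_{J\subseteq I(\alpha)}\Big(\#I(\alpha)-\#J+\#W_J(\alpha)\Big).
\end{equation}
This number depends only on \(\alpha\) and the characteristic sequence. By K\"onig's theorem, it is the largest number of indices \(j\in I(\alpha)\) that can be assigned pairwise different monomials \(a\in W_j(\alpha)\). It would be the generic rank of \(A(\alpha)\) if the entries with \(a\in W_j(\alpha)\) were independent variables \cite{Edm67}. Proposition~\ref{prop:entries} turns out to be a sufficient substitute for independence.

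\begin{proposition} \label{prop:rank}
Let \(0<\alpha<1\). Then \(\rank A(\alpha)\leq r(\alpha)\) for every \(c\), with equality on a non-empty Zariski open set.
\end{proposition}

\begin{proof}
We drop \(\alpha\) from the notation. Let \(A_J\) be the submatrix formed by the rows in \(J\). Its columns outside \(W_J\) are zero, which gives the inequality. It remains to prove that \(A\) has rank at least \(r\) over the field \(\CC(c)\) of rational functions.

Let \(J\) be the set of rows that occur in some linear relation among the rows over \(\CC(c)\). Then \(\rank A=\#I-\#J+\rank A_J\). So it suffices to show that the columns of \(A_J\) indexed by \(W_J\) are linearly independent. A general relation \(\varphi=(\varphi_i)_{i\in J}\) satisfies
\[ \varphi A_J=0,\qquad\varphi_i\neq0\ \text{ for all } i\in J. \]
Suppose that \(A_J\psi=0\) for a vector \(\psi\) with non-empty support \(Q\subseteq W_J\). Let \(j\) be the largest element of \(J\) such that \(Q\cap W_j\neq\emptyset\).

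\smallskip
\emph{Step 1: the function \(\nu_j\) is injective on \(Q\cap W_j\).} Let \(a\in Q\cap W_j\), and suppose that \(s_j(a)+1<e_j\alpha\). Take \(a'\) from Lemma~\ref{lem:nu}(2). For \(i\in J\) with \(i>j\), the choice of \(j\) gives \(\nu_i(a')\leq\nu_i(a)<0\). Hence \(A_{j,a'}\) is the only non-zero entry in the column \(a'\) of \(A_J\). This contradicts \(\varphi A_J=0\).

Together with Lemma~\ref{lem:nu}(1), this shows that \(e_j\alpha-1\leq s_j(a)<e_j\alpha\). So all elements of \(Q\cap W_j\) have the same \(s_j\), and thus the same \(a_{j+1},\dots,a_{g+1}\). Injectivity now follows from Lemma~\ref{lem:semigroup}.

\smallskip
\emph{Step 2: one parameter moves exactly one entry in \(J\times Q\).} Let \(b\) be the element of \(Q\cap W_j\) at which \(\nu_j\) is largest, and put \(\rho:=\nu_j(b)\geq 0\). By Step 1, \(\nu_j(a)<\rho\) for all other \(a\in Q\). If \(\rho=0\), then row \(j\) of \(A_J\psi=0\) reads \(A_{j,b}\psi_b=0\), against Proposition~\ref{prop:entries}(3). So \(\rho>0\). Put \(\partial:=\partial/\partial c_{j,\rho}\). Then \(\partial A_{j,b}\neq0\) by Proposition~\ref{prop:entries}(4).

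Let \((i,a)\in J\times Q\) be any other pair. If \(\nu_i(a)<0\), then \(A_{i,a}=0\). Otherwise \(i\leq j\). For \(i=j\) we have \(\nu_j(a)<\rho=d_j(j,\rho)\). For \(i<j\), Lemma~\ref{lem:nu}(1) and \eqref{eq:d} give
\[ \nu_i(a)<\nu_j(a)+\beta_j-\beta_i\leq\rho+\beta_j-\beta_i\leq d_i(j,\rho). \]
In both cases \(\partial A_{i,a}=0\), by Proposition~\ref{prop:entries}(2).

\smallskip
Finally, differentiate \(A_J\psi=0\) and multiply by \(\varphi\) on the left:
\[ 0=\varphi\,(\partial A_J)\,\psi+\varphi A_J\,(\partial\psi)=\varphi_j\,(\partial A_{j,b})\,\psi_b . \]
The right-hand side is non-zero, a contradiction.
\end{proof}

\subsection{Generic \texorpdfstring{\(b\)}{b}-exponents} \label{sec:generic}

We can now state the formula that replaces \eqref{eq:yano}.

\begin{theorem} \label{thm:main}
Let \(f:(\CC^2,\boldsymbol0)\to(\CC,0)\) define any singular plane branch, and let \(f_c\) be the \(\mu\)-constant deformation of Section~\ref{sec:deformation}. For all \(c\) in a non-empty Zariski open set, the \(b\)-exponents \(\alpha_1,\dots,\alpha_\mu\) of \(f_c\) are given by
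\[ \sum_{k=1}^\mu t^{\alpha_k}=\sum_{0<\alpha<1}\Big(r(\alpha)\,t^\alpha+\big(\#I(\alpha)-r(\alpha)\big)\,t^{\alpha+1}\Big), \]
with \(r(\alpha)\) as in \eqref{eq:r}. For an arbitrary branch with the same characteristic sequence, the formula holds with each \(r(\alpha)\) replaced by some integer between \(0\) and \(r(\alpha)\).
\end{theorem}

\begin{proof}
By \eqref{eq:count} and Lemma~\ref{lem:large}, Lemma~\ref{lem:periods} applies to every \(f_c\). It gives the formula with \(\rank A(\alpha)\) in place of \(r(\alpha)\). Now apply Proposition~\ref{prop:rank} to the finitely many \(\alpha\in(0,1)\) with \(I(\alpha)\neq\emptyset\). The last assertion is the case \(c=0\), since \(f\) was arbitrary.
\end{proof}

\begin{corollary} \label{cor:yano}
Yano's conjecture holds for \(f\) if and only if
\begin{equation} \label{eq:hall}
\#W_J(\alpha)\geq\#J\qquad\text{for all } 0<\alpha<1\text{ and all } J\subseteq Y(\alpha).
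\end{equation}
This condition holds if no number less than \(1\) is repeated in \eqref{eq:yano}, and in particular if the monodromy has simple eigenvalues. If it fails, no branch with the characteristic sequence of \(f\) has \eqref{eq:yano} as its \(b\)-exponents. In all cases, each number in \eqref{eq:yano} occurs at least once among the generic \(b\)-exponents.
\end{corollary}

\begin{proof}
For \(j\in I(\alpha)\), the set \(W_j(\alpha)\) is non-empty exactly when \(j\in Y(\alpha)\). Hence
\[ r(\alpha)=\min_{J\subseteq Y(\alpha)}\big(\#Y(\alpha)-\#J+\#W_J(\alpha)\big). \]
So \(r(\alpha)\leq\#Y(\alpha)\), with equality for all \(\alpha\) precisely under \eqref{eq:hall}. Moreover \(r(\alpha)\geq1\) whenever \(Y(\alpha)\neq\emptyset\). Now compare Theorem~\ref{thm:main} with the multiplicities at the end of Section~\ref{sec:yano}. If the monodromy has simple eigenvalues, the \(b\)-exponents are distinct modulo \(\ZZ\), so \(\#I(\alpha)\leq1\).
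\end{proof}

\begin{theorem} \label{thm:counter}
Every branch with characteristic sequence \((20,24,39)\) has \(67/60\) as a \(b\)-exponent. This number is not in \eqref{eq:yano}, so Yano's conjecture is false for these branches.
\end{theorem}

\begin{proof}
Here \(e_1=4\), \(n_1=5\), \(n_2=4\) and \(\Gamma=\langle20,24,135\rangle\). For \(\alpha=7/60\) we find
\[
\begin{array}{c|ccccc}
j & n_j\bb_j\alpha & \bb_j\alpha & e_{j-1}\alpha & \sigma_j & \nu_j(0)\\ \hline
1 & 14 & 14/5 & 7/3 & 11/120 & 12\\
2 & 63 & 63/4 & 7/15 & 59/540 & 4
\end{array}
\]
Thus \(I(\alpha)=Y(\alpha)=\{1,2\}\), and \(\alpha+1\) is not in \eqref{eq:yano}. Every \(a\neq0\) has \(w_j(a)\geq20\), so \(W_1(\alpha)=W_2(\alpha)=\{0\}\) and \(r(\alpha)=1\). By Theorem~\ref{thm:main}, \(\alpha+1\) has multiplicity at least \(2-1=1\) for every such branch.
\end{proof}

The same proof works for \((5k,6k,6k+15)\) and \(\alpha=7/(15k)\), for all \(k\geq4\) prime to \(15\) with \(k\neq7\). There \(\nu_1(0)=3k\) and \(\nu_2(0)=3k-8\) are non-negative and less than \(n=5k\).

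\begin{remark}
The failure of the conjecture can also be checked from classical results alone. For the thirteen exceptional divisors \(E\) of the minimal resolution of a branch of type \((20,24,39)\), one has
\[
\begin{array}{c|ccccccccccccc}
v_E(f) & 20&24&48&72&96&120&124&128&132&135&268&404&540\\
v_E(\dd x\wedge\dd y)+1 & 2&3&5&7&9&11&12&13&14&15&29&44&59\\
v_E(\mathfrak m) & 1&1&2&3&4&5&5&5&5&5&10&15&20
\end{array}
\]
where \(\mathfrak m\) is the maximal ideal. A term \(t^{\alpha-1}\) with \(\alpha<1\) can occur in a period of \(\omega\) only if \(\alpha\geq\min_E(v_E(\omega)+1)/v_E(f)\) \cite[\S4]{Var82}. For \(\omega\in\mathfrak m\,\Omega^2\), this minimum is at least \(16/120>7/60\). The monodromy of a branch has finite order \cite{Le72}, so periods contain no logarithms. By \cite[Thm.~13]{Var80}, the multiplicity of a \(b\)-exponent \(\alpha<1\) is then the dimension of the space of coefficients of \(t^{\alpha-1}\) in the cohomology classes \([\omega/\dd f]\). For \(\alpha=7/60\), this space is spanned by the coefficient coming from \(\dd x\wedge\dd y\). So the multiplicity is at most one, whereas \eqref{eq:yano} predicts two.
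\end{remark}

\begin{remark}
The example shows where the argument of \cite{Bla21} breaks down; we refer to the last section of its arXiv version. That argument produces a non-zero cohomology class for each candidate of each rupture divisor, and counts classes attached to different divisors as independent. For the two candidates equal to \(7/60\), the two classes coincide: both are the coefficient of \(t^{7/60-1}\) in \([\dd x\wedge\dd y/\dd f_c]\). By Proposition~\ref{prop:entries}(4), for generic \(c\) this single class is non-zero on both \(\gamma_1\) and \(\gamma_2\).
\end{remark}

\end{document}
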